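\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,centering]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\boldsymbol{A}}
\newcommand{\va}{\boldsymbol{a}}
\newcommand{\vb}{\boldsymbol{b}}
\newcommand{\vq}{\boldsymbol{q}}
\newcommand{\hh}{\mathcal{H}^{N-1}}
\newcommand{\ut}{\widetilde{u}}
\newcommand{\cm}{\mathfrak{c}}
\newcommand{\df}{\mathfrak{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}
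\numberwithin{equation}{section}

\begin{document}

\title[The dimension of entropy production]{The chain rule for divergence-measure entropy fluxes and the dimension of entropy production}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the divergence-measure fields generated by the entropies of a nondegenerate scalar conservation law in $N$ variables. For every bounded solution with finite entropy production, we prove that the classical chain rule holds outside a set of Hausdorff dimension at most $N-1$. Hence the entropy production is singular and, unless it vanishes, it has dimension exactly $N-1$. This holds for every $N$, with no $BV$ regularity and no sign condition. An example with a small measure source shows that, for $N\ge3$, the exceptional set cannot in general be replaced by the jump set.
\end{abstract}

\maketitle

\section{Introduction}

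Bounded vector fields whose divergence is a measure have normal traces, satisfy Gauss--Green formulas and can be paired with $BV$ functions \cite{Anz,CF}. In this theory the jump parts of the relevant measures are computed from traces, and the difficulty lies in the diffuse parts. For the pairing with a $BV$ function, these have been described by Comi, Crasta, De Cicco and Malusa \cite{CCDM} by means of the coarea formula; see \cite{ADM,CDM} for related chain rules. However, the fields which motivated \cite{CF} are the entropy fluxes of bounded solutions to conservation laws, and for these no $BV$ regularity is available.

The setting is as follows. Let $\Omega\subset\R^N$ be open, $N\ge2$, let $\A\in C^{N+1}(\R;\R^N)$ and $\va:=\A'$. An entropy pair consists of $\eta\in C^2(\R)$ and $\vq\colon\R\to\R^N$ with $\vq'=\eta'\va$. A function $u\in L^\infty(\Omega)$ is a \emph{quasi-solution} if
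\begin{equation}\label{f:kin}
\va(v)\cdot\nabla_x\chi=\partial_v m,\qquad \chi(x,v):=\chi_{\{u>v\}}(x),
\end{equation}
for a signed Radon measure $m$ on $\Omega\times\R$. This is the case if $\vq(u)$ is a divergence-measure field for every convex, possibly nonsmooth, entropy \cite{DOW,Mar1}. The class contains the bounded entropy solutions of $\partial_tu+\Div_x\boldsymbol f(u)=g\in L^1_{\rm loc}$ in $N-1$ space dimensions, for which $\A(v)=(v,\boldsymbol f(v))$. Throughout the paper we assume that
\begin{equation}\label{f:W}
W(v):=\det\big(\va(v),\va'(v),\dots,\va^{(N-1)}(v)\big)\neq0\qquad\text{for a.e. }v\in\R .
\end{equation}
Every smooth flux satisfying the nondegeneracy condition of Lions, Perthame and Tadmor \cite{LPT} has this property (see Remark~\ref{r:flux}).

De Lellis, Otto and Westdickenberg \cite{DOW} proved that a quasi-solution has a rectifiable jump set $J$, and computed $\Div\vq(u)$ on $J$. They left open whether entropy can be produced elsewhere (see also \cite{COW}). In one space dimension this does not happen for entropy solutions \cite{DR,BM}, nor for solutions of Burgers' equation with finite entropy production \cite{Mar2}. We refer to \cite{AMT} for further one-dimensional results; the multidimensional question is recorded there as open. In several dimensions, Silvestre \cite{Sil} proved that entropy solutions do not dissipate outside the \emph{closure} of $J$ (see also \cite{BBM}), but this closure can be the whole domain. Marconi \cite{Mar1}, extending \cite{LO}, proved that the non-Lebesgue points of a quasi-solution form a set of dimension at most $N-1$. This does not locate the entropy production. As far as we know, for $N\ge3$ no published result excludes even an absolutely continuous part.

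\smallskip
Our purpose is to determine the dimension of the entropy production, for all quasi-solutions and all $N$. We show in Theorem~\ref{t:main} that there is a single signed measure $\df$ such that, for every entropy pair,
\[
\Div\vq(u)=\eta'(\ut)\,\Div\A(u)\res(\Omega\setminus J)
+\big(\vq(u^+)-\vq(u^-)\big)\cdot\nu_J\,\hh\res J-\eta''(\ut)\,\df ,
\]
where $\ut$ is the approximate limit of $u$. The main point is that
\[
\text{\emph{$\df$ is concentrated on a set of Hausdorff dimension at most $N-1$.}}
\]
In particular, the dissipation of any bounded entropy solution lives in codimension one. As a further application, a quasi-solution which is H\"older continuous with \emph{any} positive exponent, or which belongs to $W^{\sigma,p}$ with $\sigma p>1$, satisfies the classical chain rule in the whole domain (Corollary~\ref{c:sob}). The commutator method \cite{CET} needs one third of a derivative for this conclusion.

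In the class of quasi-solutions the bound on the dimension cannot be improved to $\sigma$-finiteness of $\hh$: for every $N\ge3$, Example~\ref{e:opt} has $\df\ne0$. In that example $\Div\A(u)$ is a measure of arbitrarily small mass. We do not decide here whether $\df=0$ for entropy solutions without source.

\smallskip
The proof is by contradiction and uses two successive blow-ups. If the statement fails, then $m$ charges the graph of $\ut$ over a set where the oscillation of $u$ decays like a power of the radius. A covering argument with ellipsoids adapted to the flux selects scales at which this property survives in the limit. The first blow-up produces a solution of the multidimensional Burgers equation with $m\ge0$. For such a solution, the term which is usually discarded in Kruzhkov's doubling of variables is small at small scales. After a second blow-up this term vanishes. This means that the limit omits the values at which it dissipates, which is impossible if it dissipates on its own graph.

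\medskip
The paper is organized as follows. In Section~\ref{s:prelim} we fix the notation and prove some estimates for \eqref{f:kin}. In Section~\ref{s:chain} we state the main theorem and identify $\df$. Section~\ref{s:blow} contains the blow-up procedure. In Section~\ref{s:dim} we complete the proof and derive its consequences, and in Section~\ref{s:opt} we construct the example.

\section{Notation and preliminary results}\label{s:prelim}

\subsection{Measures and divergence-measure fields}
We write $|E|$ for the Lebesgue measure of $E$, $B_r:=B_r(0)$, and $\pi(x,v):=x$. A number is \emph{dyadic} if it is an integer power of $2$.

Let $\mu$ be a nonnegative Radon measure and let $Z$ be a Borel set. If $\limsup_{r\to0}r^{-t}\mu(B_r(x))=\infty$ on $Z$, then $\mathcal H^t(Z)=0$. If $\mu(B_r(x))=o(r^{N-1})$ on $Z$ and $\hh(Z)<\infty$, then $\mu(Z)=0$ (see \cite[Theorem 2.56]{AFP}). Moreover, $\liminf_{r\to0}r^{-N}\mu(B_r(x))>0$ for $\mu$-a.e.\ $x$. We also recall that, if the divergence of a bounded field is a measure, then it vanishes on $\hh$-null sets \cite[Proposition 3.1]{CF}.

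\subsection{Kinetic pairs and quasi-solutions}
Blow-ups may be unbounded, so we need the following notion.

\begin{definition}
Let $U\subset\R^N$ be open and let $I$ be an open interval. A \emph{kinetic pair} on $U\times I$ with velocity $\va$ consists of a Borel function $u\colon U\to[-\infty,\infty]$ and a signed Radon measure $m$ on $U\times I$ satisfying \eqref{f:kin} there. We set $\mu:=\pi_\#|m|$.
\end{definition}

For $\varphi\in C^1_c(U)$, equation \eqref{f:kin} shows that the $v$-marginal of $\varphi m$ is $M_\varphi(v)\,dv$, where $M_\varphi$ is locally Lipschitz and
\begin{equation}\label{f:profile}
M_\varphi'(v)=-\int_{\{u>v\}}\va(v)\cdot\nabla\varphi\,dx .
\end{equation}
Hence, if $Z\subset I$ is a Lebesgue null Borel set, $m$ vanishes on all rectangles in $U\times Z$, so that
\begin{equation}\label{f:acv}
|m|(U\times Z)=0 .
\end{equation}
If $m\ge0$, then $M_\varphi(v)=\int\varphi\,dm_v$ for a weakly continuous family of nonnegative measures $m_v$, defined for every $v\in I$.

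Given a quasi-solution $u$, we subtract from $m$ a measure independent of $v$, so that $m=0$ for $v>\|u\|_\infty$. We fix $\ell>\|u\|_\infty$ and regard $(u,m)$ as a kinetic pair on $\Omega\times I$, with $I=(-\ell,\ell)$. Then $M_\varphi(v)=\int_{\{u>v\}}(\A(u)-\A(v))\cdot\nabla\varphi\,dx$, and therefore
\begin{equation}\label{f:divq}
\begin{gathered}
m=-\Div\A(u)\otimes dv\quad\text{for }v<-\|u\|_\infty,\\
\Div\vq(u)=\eta'(-\ell)\Div\A(u)-\pi_\#(\eta''m).
\end{gathered}
\end{equation}
We define
\begin{align*}
J&:=\Big\{x\in\Omega:\ \limsup_{r\to0}r^{1-N}\mu(B_r(x))>0\Big\},\\
S&:=\Big\{x\in\Omega:\ \limsup_{r\to0}r^{1-N-\kappa}\mu(B_r(x))=\infty\ \text{ for every }\kappa>0\Big\}.
\end{align*}
These are Borel sets, $J\subset S$, and $\dim_{\mathcal H}S\le N-1$. The set $S$ is the one used in \cite{LO,Mar1}.

By \eqref{f:W}, the set $\{v:\va(v)\cdot\xi=0\}$ is null for every $\xi\ne0$. Thus the following result of \cite{DOW} applies.

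\begin{theorem}\label{t:DOW}
If $u$ is a quasi-solution, then $J$ is countably $\hh$-rectifiable, $u$ has strong traces $u^\pm$ at $\hh$-a.e.\ point of $J$, and for every entropy pair
\[
\Div\vq(u)\res J=\big(\vq(u^+)-\vq(u^-)\big)\cdot\nu_J\,\hh\res J .
\]
\end{theorem}

\begin{remark}\label{r:flux}
Let $\va$ be smooth and suppose that, locally in $v$, $|\{v:|\va(v)\cdot\xi|<\delta\}|\le C\delta^\alpha$ for some $\alpha>0$ and all unit vectors $\xi$. Then the derivatives of $\va$ at any point $v_0$ span $\R^N$ (see \cite[Section 2.3]{Sil}). In a suitable basis the components of $\va$ vanish at $v_0$ to distinct finite orders, so $W$ vanishes there to finite order. Hence \eqref{f:W} holds. It also holds if $\va$ is analytic with linearly independent components.
\end{remark}

\subsection{Anisotropic rescalings}
We use the two-parameter scaling of \cite[Section 3]{Sil}. A compact nondegenerate interval $\Lambda\subset I$ is \emph{regular} if $W\neq0$ on $\Lambda$. By \eqref{f:W}, every open subinterval of $I$ contains a regular one. We denote by $u_\Lambda$ the projection of $u$ onto $\Lambda$.

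For $v\in\Lambda$ and $\delta>0$, let $L_{v,\delta}$ be the matrix with columns $\delta^k\va^{(k)}(v)/k!$, $k=0,\dots,N-1$. For $T>0$ we set
\[
E=E(x,v;T,\delta):=x+TL_{v,\delta}B_1,\qquad \cm(E):=\frac{\delta^2}{T}\,|\det(TL_{v,\delta})| .
\]
These ellipsoids increase with $T$ and with $\delta$, and $|E|$ is comparable to $T^N\delta^{N(N-1)/2}$. We write $RE:=E(x,v;RT,\delta)$.

The \emph{rescaling of $(u,m)$ on $E$} is the pair
\[
\hat u(z):=\frac{u(x+TL_{v,\delta}z)-v}{\delta},\qquad
\hat m:=\frac{(\Phi^{-1})_\#m}{\cm(E)},
\]
where $\Phi(z,w):=(x+TL_{v,\delta}z,\,v+\delta w)$. It is a kinetic pair with velocity $\hat\va(w):=L_{v,\delta}^{-1}\va(v+\delta w)$. Since $\|L_{v,\delta}^{-1}\|\le C\delta^{1-N}$ for $\delta\le1$, Taylor's formula gives
\begin{equation}\label{f:moment}
\hat\va\to\vb\quad\text{in }C^N_{\rm loc}(\R)\ \text{ as }\delta\to0,\qquad \vb(w):=(1,w,\dots,w^{N-1}),
\end{equation}
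uniformly for $v\in\Lambda$. If $\va=\vb$, which is the velocity of the multidimensional Burgers equation, then $\hat\va=\vb$ for all $v$ and $\delta$. The matrices $\hat L$ associated with $\hat\va$ satisfy
\begin{equation}\label{f:comp}
L_{v,\delta}\,\hat L_{w,\delta'}=L_{v+\delta w,\delta\delta'} .
\end{equation}

\subsection{Estimates for kinetic pairs}
In this subsection $\Lambda$ is a regular interval. Constants and smallness thresholds depend only on $N$, $|\Lambda|$, an upper bound for $\|\va\|_{C^N(\Lambda)}$ and a lower bound for $|W|$ on $\Lambda$. We fix a mollifier $K\in C_c^\infty(B_1)$, and we set $K_r:=r^{-N}K(\cdot/r)$ and $s:=1/(N+1)$.

\begin{lemma}\label{l:poinc}
Let $(u,m)$ be a kinetic pair, let $I'=(v,v+\delta)\subset\Lambda$ with $\delta$ small, and let $E=E(x,v;T,\delta)$ with $2E\subset U$. Then, for every $t\in I'$,
\[
\min\big\{|E\cap\{u>t\}|,\,|E\cap\{u\le t\}|\big\}\le C\Big(|2E\cap\{u\in I'\}|+\frac{T}{\delta^2}\,|m|(2E\times I')\Big).
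\]
\end{lemma}

\begin{proof}
After rescaling we may assume that $E=B_1$, $I'=(0,1)$, $T=\delta=1$, and that $\va$ is close to $\vb$. Let $X$ be the quantity in parentheses and let $g:=\chi(\cdot,t)$. There is $\psi\in C^1_c((0,1);\R^N)$, with $\|\psi\|_{C^1}\le C$, such that $\int\psi\otimes\va\,dv={\rm Id}$. Testing \eqref{f:kin} with $\psi$, we get $Dg=\sigma+\Div G$ in $B_2$, where
\[
\sigma:=-\pi_\#(\psi'm),\qquad G:=g\,{\rm Id}-\int\psi\otimes\va\;\chi\,dv .
\]
The field $G$ is bounded and vanishes outside $\{0<u<1\}$. Hence $|\sigma|(B_2)+\int_{B_2}(|G|+|G|^2)\le CX$. We extend $\sigma$ and $G$ by zero outside $B_2$.

The field $V(z):=\int_0^1 r^{-1}zK_r(z)\,dr$ is integrable and compactly supported in $B_1$. Its divergence is the Dirac mass at $0$ minus $K$, and its Fourier transform is bounded by $C/|\xi|$. Therefore
\[
g-K*g=V*\sigma+V*\Div G\quad\text{in }B_1,\qquad \|V*\sigma\|_{L^1}+\|V*\Div G\|_{L^2}^2\le CX .
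\]
It follows that $|g-K*g|\le1/4$ in $B_1$ outside a set of measure $CX$. Moreover $|\nabla K*g|\le CX$ in $B_1$. If $X$ is small, the oscillation of $K*g$ on $B_1$ is at most $1/4$, so $g$ is constant outside the exceptional set. If $X$ is not small, there is nothing to prove.
\end{proof}

The next three estimates are variants of known ones. The first is a velocity averaging lemma \cite{LPT}. The second is a De Giorgi iteration, a method brought to this subject in \cite{Sil}. The proof of the third follows Marconi's idea \cite{Mar1} of transporting along $N$ consecutive levels.

\begin{lemma}\label{l:est}
Let $(u,m)$ be a kinetic pair on $U\times I$, with $B_2\subset U$, and let $H:=|m|(B_2\times\Lambda)$.
\begin{itemize}
\item[(i)] If $|h|\le1$, then $\int_{B_1}|u_\Lambda(x+h)-u_\Lambda(x)|\,dx\le C|h|^s(1+H)$.
\item[(ii)] There is $P=P(N)$ such that, if $b$ is dyadic and small, $[t,t+2b]\subset\Lambda$ and $|B_2\cap\{u>t\}|\le b^P$, then $|B_1\cap\{u>t+2b\}|\le CbH$. The symmetric statement holds for sublevel sets.
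\item[(iii)] If $\eps$ is small and $B_{\eps^{-N}}\subset U$, then
\[
\inf_{c\in\R}\int_{B_1}|u_\Lambda-c|\,dx\le C\eps+\eps^{-C}|m|(B_{\eps^{-N}}\times\Lambda).
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) We may assume that $|h|$ is small. Divide $\Lambda$ into intervals $I'=(v,v+\delta)$ with $\delta$ comparable to $|h|^s$. Let $T=C\delta^2$, with $C$ so large that $h\in TL_{v,\delta}B_{1/2}$. For each $I'$, cover $B_1$ by ellipsoids $\frac12E_i$, with $E_i=E(x_i,v;T,\delta)$, such that the sets $2E_i\subset B_2$ have bounded overlap. By Lemma~\ref{l:poinc}, for $t\in I'$,
\[
\int_{B_1}|\chi(x+h,t)-\chi(x,t)|\,dx\le C\big(|B_2\cap\{u\in I'\}|+|m|(B_2\times I')\big).
\]
It remains to integrate in $t\in I'$ and to sum over $I'$.

(ii) Put $Y(t,r):=|B_r\cap\{u>t\}|$ for $1\le r\le2$, and $P:=N^2+3N+1$. Suppose that $Y(t,r)\le b^P$. Divide $(t,t+b)$ into $1/b$ intervals $I'$ of length $\delta=b^2$, and take $T=\delta^2$. The corresponding ellipsoids have volume greater than $2b^P$, so the minimum in Lemma~\ref{l:poinc} is its first entry. Covering $B_{r-b}$ as before, we obtain
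\[
Y(t+b,r-b)\le C\big(|B_r\cap\{u\in I'\}|+|m|(B_r\times I')\big).
\]
Averaging over $I'$ gives $Y(t+b,r-b)\le Cb\,(Y(t,r)+H)$.

Now let $b_j:=2^{-j}b$ and $Y_j:=Y(t+\sum_{i<j}b_i,\,2-\sum_{i<j}b_i)$. If $H\le Y_j\le b_j^P$, then $Y_{j+1}\le2Cb\,b_j^P\le b_{j+1}^P$. Thus either $Y_j\to0$, or at the first index with $Y_j<H$ we get $Y_{j+1}\le2CbH$. In both cases the claim follows.

(iii) Let $H':=|m|(B_{\eps^{-N}}\times\Lambda)$; we may assume $H'\le1$. Put $r:=\eps^{1/s}$ and $Q(y,v):=(K_r*\chi(\cdot,v))(y)$. This function is nonincreasing in $v$ and $C/r$-Lipschitz in $y$. Let $[v_0,v_0+\eps]\subset\Lambda$, and let $\psi$ be a standard bump of integral one on $(v_0,v_0+\eps^Nr)$. For $|y|,|t|\le C\eps^{1-N}$, equation \eqref{f:kin} gives
\[
\Big|\frac{d}{dt}\int Q(y+t\va(v),v)\psi(v)\,dv\Big|
=\Big|\int\partial_v\big[K_r(y+t\va(v)-x)\psi(v)\big]\,dm\Big|\le\eps^{-C}H'.
\]
On the support of $\psi$ we have $|t||\va(v)-\va(v_0)|\le C\eps r$. Hence
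\begin{equation}\label{f:transport}
Q(y+t\va(v_0),v_0+\eps)\le Q(y,v_0)+C\eps+\eps^{-C}H'.
\end{equation}
Let $y,z\in B_1$ and $[v,v+N\eps]\subset\Lambda$. Since $\vb(0),\dots,\vb(N-1)$ form a basis, \eqref{f:moment} shows that $z-y=\sum_{i=0}^{N-1}t_i\va(v+i\eps)$ with $|t_i|\le C\eps^{1-N}$. Using \eqref{f:transport} $N$ times, we find
\[
Q(z,v+N\eps)\le Q(y,v)+C\eps+\eps^{-C}H'.
\]
After integration in $v$, this bounds the oscillation of $K_r*u_\Lambda$ on $B_1$ by $C\eps+\eps^{-C}H'$. Finally, $\|u_\Lambda-K_r*u_\Lambda\|_{L^1(B_1)}\le C\eps$ by (i).
\end{proof}

\begin{remark}\label{r:osc}
Let $\omega(r)$ be the mean oscillation of $u_\Lambda$ on $B_r(x)$. The function $u(x+r\,\cdot)$ solves \eqref{f:kin} with a measure whose total variation on $B_R\times I$ is $r^{1-N}\mu(B_{Rr}(x))$. Hence (iii) gives $\omega(r)\to0$ whenever $\mu(B_r(x))=o(r^{N-1})$. Moreover, if
\[
\mu(B_r(x))\le C_0r^{N-1}(r/r_0)^\kappa\qquad\text{for }r_1\le r\le r_0,
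\]
with $\kappa>0$, then $\omega(r)\le C(r/r_0)^{\theta_1}$ in the same range, with $C$ and $\theta_1>0$ independent of $r_0,r_1$. To see this, choose $\eps=(r/r_0)^{\theta_1}$ with $\theta_1$ small.
\end{remark}

\section{The chain rule and its defect}\label{s:chain}

The following theorem is the main result of the paper.

\begin{theorem}\label{t:main}
Let $\A\in C^{N+1}(\R;\R^N)$ satisfy \eqref{f:W}, and let $u\in L^\infty(\Omega)$ be a quasi-solution. Then the following hold.
\begin{itemize}
\item[(i)] $\mu$-almost every point of $\Omega\setminus J$ is a Lebesgue point of $u$. There is a signed Radon measure $\df$ on $\Omega$, concentrated on $\Omega\setminus J$ and vanishing on sets of finite $\hh$ measure, such that for every entropy pair
\begin{equation}\label{f:chain}
\Div\vq(u)\res(\Omega\setminus J)=\eta'(\ut)\,\Div\A(u)\res(\Omega\setminus J)-\eta''(\ut)\,\df .
\end{equation}
\item[(ii)] The measure $\df$ is concentrated on $S$. Consequently,
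\[
\Div\vq(u)=\eta'(\ut)\,\Div\A(u)\quad\text{on }\Omega\setminus S,\qquad\text{and}\qquad\dim_{\mathcal H}S\le N-1 .
\]
\end{itemize}
\end{theorem}

We prove (i) here, and (ii) in Section~\ref{s:dim}. Part (i) amounts to an explicit disintegration of $m$. A formula in the same spirit is known for the planar eikonal equation with entropy productions in $L^p$; see \cite{LLP} and the references therein.

\begin{proof}[Proof of Theorem~\ref{t:main}\,{\rm(i)}]
Write $m=\mu\otimes m_x$. For $\mu$-a.e.\ $x\notin J$, the measure $m_x$ is nonzero and vanishes on $(\|u\|_\infty,\ell)$, the lower $N$-density of $\mu$ at $x$ is positive, and $x$ is a Lebesgue point with respect to $\mu$ of $y\mapsto\int\psi\,dm_y$, for every $\psi\in C_c(I)$. Fix such a point. Let $r_n:=4^{-n}$, and call $n$ \emph{doubling} if
\[
\mu(B_{2r_n}(x))\le4^{N+1}\mu(B_{r_n/2}(x)).
\]
By the lower density bound, infinitely many indices are doubling.

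Take any sequence of doubling indices along which the medians of $u_n:=u(x+r_n\,\cdot)$ on $B_2$ converge, say to $c$. By Remark~\ref{r:osc}, applied to regular intervals on both sides of $c$, we have $u_n\to c$ in measure on $B_2$. Given $t>c$, we apply Lemma~\ref{l:est}(ii) in a regular interval contained in $(c,t)$, with $b$ arbitrarily small. We obtain
\[
|B_1\cap\{u_n>t\}|=o\big(r_n^{1-N}\mu(B_{2r_n}(x))\big).
\]
Let $\psi\in C^1_c((t,\ell))$, and let $\varphi\in C^1_c(B_1)$ be nonnegative and equal to $1$ on $B_{1/2}$. By \eqref{f:kin} and the doubling property,
\[
\int\varphi\Big(\frac{y-x}{r_n}\Big)\psi'(v)\,dm(y,v)=o\big(\mu(B_{r_n/2}(x))\big).
\]
Hence $\int\psi'\,dm_x=0$. The same argument works below $c$, so $\partial_vm_x$ is supported in $\{c\}$. It is not zero, because $m_x$ is nonzero and vanishes near $\ell$. Thus $c$ does not depend on the sequence, and $m_x$ is a linear combination of $\chi_{\{v<c\}}dv$ and of the Dirac mass at $c$.

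Let us check that $x$ is a Lebesgue point. Given $n$, let $n'\le n$ be the last doubling index. The decay assumption in Remark~\ref{r:osc} holds for $r_n\le r\le r_{n'}$, with $\kappa=1$ and $C_0$ independent of $n$. For a regular interval $\Lambda$, the averages of $u_\Lambda$ on $B_{r_n}(x)$ and on $B_{r_{n'}}(x)$ differ by at most $C\sum_{i=n'}^n\omega(r_i)$. This sum tends to zero, since $\omega(r_i)\le C4^{-\theta_1(i-n')}$ and $\omega(r)\to0$. So $u_\Lambda$ has approximate limit $c_\Lambda$ at $x$ for every regular $\Lambda$, and hence $\ut(x)=c$.

By the first identity in \eqref{f:divq}, on $(\Omega\setminus J)\times I$ we have
\begin{equation}\label{f:disint}
m=-\chi_{\{v<\ut(x)\}}\,\Div\A(u)\otimes dv+({\rm id},\ut)_\#\df
\end{equation}
for a measure $\df$ with $|\df|\le\mu\res(\Omega\setminus J)$. In particular $\df$ vanishes on sets of finite $\hh$ measure. The second identity in \eqref{f:divq} now gives \eqref{f:chain}.
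\end{proof}

\section{Blow-ups along calm graphs}\label{s:blow}

In this section we isolate a property which follows from the failure of Theorem~\ref{t:main}(ii), and we show that it is inherited by suitable blow-ups.

By \eqref{f:moment} and \eqref{f:comp}, there is a dimensional constant $C_N\ge1$ such that, for every regular $\Lambda$ and every sufficiently small $\delta_*$,
\begin{equation}\label{f:shape}
\|L_{v,\delta}^{-1}L_{v',\delta}\|\le C_N\qquad\text{if }v,v'\in\Lambda,\quad|v-v'|\le4\delta,\quad\delta\le\delta_* .
\end{equation}
For the velocity $\vb$ this holds with any $\delta_*$. We fix a dyadic number $c_*\le\min\{2^{-N},(1+2C_N)^{-1}\}$, and we set $\eps_*:=c_*^N/(2+C_N^N)$.

\begin{definition}\label{d:calm}
Let $(u,m)$ be a kinetic pair on $U\times I$, with $U$ bounded and $\mu(U)<\infty$. A point $(x,v)$ is \emph{calm at $(T,\delta)$} if $E=E(x,v;T,\delta)$ is contained in $U$ and
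\begin{equation}\label{f:calm}
|E\cap\{|u-v|>\delta\}|\le\eps_*|E|,\qquad \mu(E)\le\cm(E).
\end{equation}
Let $F\subset U$ be compact and let $\Lambda$ be regular. The graph $\Gamma$ of a continuous function $f\colon F\to\Lambda$ is a \emph{calm graph} if $m\res\Gamma$ is nonnegative and nonzero, and there are $\theta\in(0,1]$ and dyadic numbers $T_*,\delta_*$ such that:
\begin{itemize}
\item[(a)] \eqref{f:shape} holds and $\osc_F f\le4\delta_*$;
\item[(b)] every point of $\Gamma$ is calm at all dyadic $(T,\delta)$ with $T\le T_*$ and $T^\theta<\delta\le\delta_*$.
\end{itemize}
\end{definition}

Ellipsoids attached to different levels have different orientations, so in general they satisfy no covering theorem. Calmness restores an engulfing property, analogous to that of Monge--Amp\`ere sections \cite{CG}.

\begin{lemma}\label{l:engulf}
Assume \eqref{f:shape}. Let $v,v'\in\Lambda$ with $|v-v'|\le4\delta_*$, and let $\delta\le\delta_*$ be dyadic. Suppose that $(x,v)$ and $(y,v')$ are calm at $(T,\delta')$ for all dyadic $\delta'\in[\delta,\delta_*]$. If $E(x,v;c_*T,\delta)$ meets $E(y,v';c_*T,\delta)$, then
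\[
|v-v'|\le2\delta\qquad\text{and}\qquad E(y,v';c_*T,\delta)\subset E(x,v;T,\delta).
\]
\end{lemma}

\begin{proof}
We argue by downward induction on $\delta'$, starting from $\delta_*$. Suppose that $|v-v'|\le4\delta'$. The two ellipsoids with parameters $(c_*T,\delta')$ meet, so \eqref{f:shape} gives $E(y,v';c_*T,\delta')\subset E(x,v;T,\delta')$. By the choice of $\eps_*$, the two exceptional sets in \eqref{f:calm} cannot cover $E(y,v';c_*T,\delta')$. Hence at some point $u$ is within $\delta'$ of both $v$ and $v'$. This gives $|v-v'|\le2\delta'=4(\delta'/2)$.
\end{proof}

From now on $R_*:=2^{N+2}$. The choice of scales in the next proof is modeled on Pliss' lemma on hyperbolic times \cite{Pli}.

\begin{proposition}\label{p:blow}
Let $(u,m)$ have a calm graph, and let $\lambda_k$ be nonnegative measures on $U$ with $\lambda_k(U)\to0$. Put $T_k:=2^{-k}$. Then, along a subsequence, there are $x_k\in F$ and dyadic numbers $d_k\in[T_k,T_k^\theta]$ such that the ellipsoids $E_k:=E(x_k,f(x_k);T_k,d_k)$ have the following properties.
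\begin{itemize}
\item[(i)] $\lambda_k(R_*E_k)=o(\cm(E_k))$.
\item[(ii)] The rescalings $(\hat u_k,\hat m_k)$ on $E_k$ converge, almost everywhere and locally weakly$^*$ respectively, to a kinetic pair $(\hat u,\hat m)$ on $B_{R_*}\times\R$ with velocity $\vb$. The measure $\hat m$ is finite and nonnegative.
\item[(iii)] The pair $(\hat u,\hat m)$ has a calm graph contained in $\overline B_{2^{N-1}}\times[-4,4]$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\nu:=\pi_\#(m\res\Gamma)\le\mu$, $\beta:=\theta/2$ and $T_*=T_{k_0}$, where we may assume $k_0\ge0$. We abbreviate $E(x,f(x);T,\delta)$ to $E(x;T,\delta)$. Constants may depend on the calm graph, but not on $k$.

\smallskip
\emph{Step 1: amplitudes and coverings.}
For $x\in F$ and $k\ge k_0$, let $\rho_k(x)$ be the largest dyadic $\delta\le\delta_*$ such that $(x,f(x))$ is not calm at $(T_k,\delta)$. If there is none, let $\rho_k(x)=0$. This is a Borel function and $\rho_k\le2^{-\theta k}$.

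Lemma~\ref{l:engulf} yields the following covering property.
\begin{itemize}
\item[(V)] Let $X\subset F$, and for $x\in X$ let $\delta(x)\in(\rho_k(x),\delta_*]$ be dyadic. Then there are at most countably many $x_i\in X$ such that the sets $E(x_i;c_*T_k,\delta(x_i))$ are disjoint, and for every $x\in X$ there is $i$ with
\[
\delta(x)\le\delta(x_i),\qquad|f(x)-f(x_i)|\le2\delta(x_i),
\]
\[
E(x;c_*T_k,\delta(x))\subset E_i^*:=E(x_i;T_k,\delta(x_i)).
\]
Moreover $\mu(E_i^*)\le\cm(E_i^*)$.
\end{itemize}
Indeed, it suffices to build a maximal disjoint family, going through the values of $\delta(x)$ in decreasing order. In particular, if $\delta(x)=\delta$ is constant, and the sets $E(x;c_*T_k,\delta)$, $x\in X$, lie in an open set $O$, then
\begin{equation}\label{f:count}
\nu(X)\le\sum_i\cm(E_i^*)\le C\,\frac{\delta^2}{T_k}\,|O| .
\end{equation}
Here and below $\nu$ is regarded as an outer measure. Letting $\delta\to0$, we see that $\rho_{k_0}>0$ $\nu$-almost everywhere.

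We regularize $\rho_k$ by setting
\[
\delta_k(x):=\max\Big\{\max_{k_0\le l\le k}2^{l-k}\rho_l(x),\ \max_{l\ge k}2^{\beta(l-k)}\rho_l(x)\Big\}.
\]
The maxima are attained, and
\begin{equation}\label{f:reg}
\rho_k\le\delta_k\le2^{-\theta k},\qquad \tfrac12\delta_k\le\delta_{k+1}\le2^{-\beta}\delta_k .
\end{equation}
We define the \emph{contact set} $F_k:=\{x\in F:\delta_k(x)=\rho_k(x)>0\}$. For $x\in F_k$ we write $E_k(x):=E(x;T_k,\delta_k(x))$ and $\cm_k(x):=\cm(E_k(x))$.

Let $R\ge1$ be dyadic, let $k$ be large and let $X\subset F_k$. By \eqref{f:reg}, we can apply (V) at the scale $RT_k/c_*$, with $\delta(x)=2R\delta_k(x)/c_*$. We obtain:
\begin{itemize}
\item[(V$_R$)] There are $x_i\in X$ such that the sets $RE_k(x_i)$ are disjoint, and ellipsoids $E_i^*$ with $|E_i^*|\le C_R|E_k(x_i)|$ and $\mu(E_i^*)\le C_R\,\cm_k(x_i)$. For every $x\in X$ there is $i$ with $\delta_k(x)\le\delta_k(x_i)$ and $E_k(x)\subset E_i^*$.
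\end{itemize}

\smallskip
\emph{Step 2: contact ellipsoids carry mass.}
We claim that there are a dyadic $R_0\ge1$ and $c_1\in(0,1)$ such that
\begin{equation}\label{f:heavy}
\mu(R_0E_k(x))\ge c_1\cm_k(x)\qquad\text{for $k$ large and }x\in F_k .
\end{equation}
Let $\hat u$ be the rescaling of $u$ on $E_k(x)$, and fix $n$ with $2^{-\beta n}<1/4$. By \eqref{f:reg}, the point $(x,f(x))$ is calm at $(T_{k+n},\delta_k(x)/4)$. So $|\hat u|\le1/4$ on a subset of $B_1$ of measure at least $V_0=V_0(n,N)>0$. Let $\tau:=\min\{V_0/4,\eps_*|B_1|/2\}$.

By \eqref{f:moment}, Lemma~\ref{l:est}(iii) applies to the rescaled pair on $[-2,2]$ with uniform constants. Thus we can choose $R_0$ and $c_1$ so that the failure of \eqref{f:heavy} implies $\int_{B_1}|\hat u_{[-2,2]}-c|\le\tau$ for some $c$. Then $|c|\le1/2$, and so $|B_1\cap\{|\hat u|>1\}|\le2\tau\le\eps_*|B_1|$. Both inequalities in \eqref{f:calm} would then hold at $(T_k,\rho_k(x))$, contrary to the definition of $\rho_k$. This proves \eqref{f:heavy}.

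For dyadic $\delta$, let $O_{k,\delta}$ be the union of the sets $E_k(x)$ with $x\in F_k$ and $\delta_k(x)=\delta$. Applying (V$_{R_0}$) to $F_k$ and using \eqref{f:heavy}, we get
\begin{equation}\label{f:cap}
\sum_\delta\frac{\delta^2}{T_k}|O_{k,\delta}|\le\sum_i\sum_{\delta\le\delta_k(x_i)}\frac{\delta^2}{T_k}|E_i^*|\le C\sum_i\cm_k(x_i)\le C\mu(U).
\end{equation}
After enlarging the constant, the resulting bound holds for every $k\ge k_0$, since $U$ is bounded.

\smallskip
\emph{Step 3: contact is frequent.}
We claim that
\begin{equation}\label{f:freq}
\limsup_{k\to\infty}\nu(F_k)>0 .
\end{equation}
Let $F_{l,n}:=\{x\in F_l:\delta_{l+n}(x)=2^{-n}\delta_l(x)\}$. For $n\ge1$, apply \eqref{f:count} to $F_{l,n}\cap\{\delta_l=\delta\}$, at the scale $T_{l+n}$, with amplitude $2^{1-n}\delta$ and $O=O_{l,\delta}$. Summing over $\delta$ and using \eqref{f:cap}, we find $\nu(F_{l,n})\le C2^{-n}$.

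Call $k$ \emph{fast} for $x$ if $\delta_{k+1}(x)<2^{-\beta}\delta_k(x)$. In this case the maximum defining $\delta_k(x)$ is not attained at any $l>k$. So $\delta_k(x)=2^{l-k}\rho_l(x)$ for some $l\le k$. By \eqref{f:reg} this forces $\delta_l(x)=\rho_l(x)$, that is, $x\in F_{l,k-l}$. If \eqref{f:freq} were false, we would get
\[
\nu(\{x:\ k\text{ is fast for }x\})\le\sum_{n=0}^{k-k_0}\min\{\nu(F_{k-n}),C2^{-n}\}\to0 .
\]
On the other hand, if $\rho_{k_0}(x)>0$, then \eqref{f:reg} shows that at least $(\theta-\beta)k-C(x)$ indices below $k$ are fast for $x$. By Fatou's lemma these two facts are incompatible with $\nu(F)>0$.

\smallskip
\emph{Step 4: choice of the points.}
Let $\Gamma_k$ be the $2^{-\beta k}$-neighborhood of $\Gamma$. Since $m^-(\Gamma)=0$, we have $m^-(\Gamma_k)\to0$. We may therefore add $\pi_\#(m^-\res\Gamma_k)$ to $\lambda_k$. Choose positive numbers $\eps_k\to0$ with $\lambda_k(U)\le\eps_k^2$. For $x\in F_k$, let
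\[
X_k(x):=\big\{y\in F_k\cap2^{N-1}E_k(x):\ \delta_k(y)=\delta_k(x),\ |f(y)-f(x)|\le4\delta_k(x)\big\}.
\]
Given $\eps>0$ and $k$ large, we discard three subsets of $F_k$.

The first consists of the points with $\delta_k(x)<T_k$. We apply \eqref{f:count}, with amplitude $2\delta$, to its part where $\delta_k=\delta$. Its measure is thus at most $C\sum_{\delta<T_k}\delta^2/T_k\le CT_k$.

The second consists of the points with $\lambda_k(R_*E_k(x))>\eps_k\cm_k(x)$. By (V$_{R_*}$), its measure is at most $C\sum_i\cm_k(x_i)\le C\lambda_k(U)/\eps_k\le C\eps_k$.

The third consists of the points with $\nu(X_k(x))<\eps\,\cm_k(x)$. We apply (V), with amplitude $2\delta$, to its part where $\delta_k=\delta$. This part is covered by the sets $X_k(x_i)$, and the disjoint ellipsoids $E(x_i;c_*T_k,2\delta)$ lie in $O_{k,\delta}$. Hence it has measure at most $C\eps\,\delta^2T_k^{-1}|O_{k,\delta}|$. By \eqref{f:cap}, the third set has measure at most $C\eps$.

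By \eqref{f:freq}, if $\eps$ is small enough, then for infinitely many $k$ some point $x_k\in F_k$ is not discarded. We set $d_k:=\delta_k(x_k)$. Property (i) holds by construction.

\smallskip
\emph{Step 5: passage to the limit.}
By \eqref{f:reg}, the point $(x_k,f(x_k))$ is calm at $(R_*T_k,2R_*d_k)$. So the total variation of $\hat m_k$ over $B_{R_*}$, including all levels, is uniformly bounded. The rescaled level intervals exhaust $\R$. By \eqref{f:moment} and Lemma~\ref{l:est}(i), the truncations of $\hat u_k$ to any $[-n,n]$ are precompact in $L^1_{\rm loc}(B_{R_*})$. A diagonal argument gives a limit pair $(\hat u,\hat m)$ with velocity $\vb$ and finite mass.

For fixed $n$ and large $k$, the set $B_{R_*}\times[-n,n]$ corresponds to a subset of $\Gamma_k$, because $d_k\le2^{-\theta k}$. Hence $\hat m_k^-(B_{R_*}\times[-n,n])\le\eps_k$, and $\hat m\ge0$. This proves (ii).

Let $\hat\Gamma_k$ be the closure of the rescaled graph of $f$ over $X_k(x_k)$. These sets lie in $\overline B_{2^{N-1}}\times[-4,4]$, and $\hat m_k^+(\hat\Gamma_k)\ge\eps$. Up to a subsequence they converge in the Hausdorff distance to a compact set $\hat\Gamma$, and $\hat m(\hat\Gamma)\ge\eps$.

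For $y\in X_k(x_k)$ we have $\rho_{k+n}(y)\le2^{-\beta n}d_k$. By \eqref{f:comp}, the conditions \eqref{f:calm} are invariant under rescaling. They pass to the limit by Fatou's lemma and by lower semicontinuity of the total variation on open sets. Thus every point of $\hat\Gamma$ is calm at $(2^{-n},\delta)$, for all large $n$ and all dyadic $\delta\in(2^{-\beta n},2]$. By Lemma~\ref{l:engulf} with $\delta_*=2$, two points of $\hat\Gamma$ with the same first coordinate coincide. Being compact, $\hat\Gamma$ is the graph of a continuous function, and (iii) follows.
\end{proof}

\section{The dimension of the entropy production}\label{s:dim}

The sign gained in Proposition~\ref{p:blow} allows us to use Kruzhkov's doubling of variables \cite{Kru}. As in Perthame's kinetic proof of uniqueness \cite{Per}, we keep track of the dissipation term.

\begin{lemma}\label{l:kru}
Let $(u,m)$ be a kinetic pair on $U\times\R$ with velocity $\vb$, where $U$ is bounded and $m$ is finite and nonnegative. Let $\zeta\in C_c^1(U)$, $\zeta\ge0$. Then there is $C$ such that, for $r$ small and every probability density $G\in C^1_c(B_r)$,
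\[
\int_{\{|u|\le5\}}\int\zeta(x)G(x-y)\,dm_{u(y)}(x)\,dy\le Cr^{s/(2N)} .
\]
\end{lemma}

\begin{proof}
Let $Y:=r^{-s/(2N)}\ge5$. Since $m$ is finite, there are $\alpha\in[-2Y,-Y]$ and $\beta\in[Y,2Y]$ with $m_\alpha(U)+m_\beta(U)\le C/Y$. Put $w:=u_{[\alpha,\beta]}$, and let $\boldsymbol B$ be a primitive of $\vb$. Integrating \eqref{f:profile}, we obtain for every $v\in[\alpha,\beta]$
\begin{align*}
m_v-m_\beta&=-\Div\big[(\boldsymbol B(w)-\boldsymbol B(v))\chi_{\{w>v\}}\big],\\
m_v-m_\alpha&=-\Div\big[(\boldsymbol B(v)-\boldsymbol B(w))\chi_{\{w<v\}}\big].
\end{align*}
Let $\varphi(x,y):=\zeta(x)G(x-y)$. We test the first identity, at $v=w(y)$, with $\varphi(\cdot,y)$ and integrate in $y$. We test the second, at $v=w(x)$, with $\varphi(x,\cdot)$ and integrate in $x$. Adding the results and dropping the nonnegative term containing $m_{w(x)}$, we get
\begin{equation}\label{f:doubling}
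\iint\varphi\,dm_{w(y)}(x)\,dy\le\frac CY+\iint G(x-y)|\nabla\zeta(x)|\,|\boldsymbol B(w(x))-\boldsymbol B(w(y))|\,dx\,dy .
\end{equation}

Cover the support of $\zeta$ by ellipsoids $E_i=E(x_i,0;T,Y)$, with $T=cY^{1-N}$, such that the sets $2E_i\subset U$ have bounded overlap. The rescaling on $E_i$ has again velocity $\vb$. For $|h|\le r\le T$, Lemma~\ref{l:est}(i) on $[-2,2]$ gives
\[
\int_{E_i}|w(x+h)-w(x)|\,dx\le CY(r/T)^s\big(|E_i|+TY^{-2}\mu(2E_i)\big).
\]
The sum of these terms is at most $CY^Nr^s$. Since $|\vb|\le CY^{N-1}$ on $[\alpha,\beta]$, the last integral in \eqref{f:doubling} is at most $CY^{2N-1}r^s=C/Y$.
\end{proof}

\begin{theorem}\label{t:nocalm}
No kinetic pair with velocity of class $C^N$ has a calm graph.
\end{theorem}

\begin{proof}
Suppose the contrary. By Proposition~\ref{p:blow} with $\lambda_k=0$, there is a pair $(u,m)$ as in Lemma~\ref{l:kru} which has a calm graph with $|f|\le4$. Let $\zeta\in C^1_c(U)$ be nonnegative and equal to $1$ near $F$.

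For $k$ large, for dyadic $\delta\in[T_k,1]$ and for $v\in\delta\Z\cap[-5,5]$, let $G_{k,v,\delta}$ be a smooth probability density such that
\[
G_{k,v,\delta}\ge\frac{c}{|\det(T_kL_{v,\delta})|}\quad\text{on }2R_*C_NT_kL_{v,\delta}B_1 .
\]
We can take it supported in $B_{CT_k}$. Define
\[
\lambda_k(Z):=\sum_\delta\sum_v\delta\int_{\{|u|\le5\}}\int_Z\zeta(x)\,G_{k,v,\delta}(x-y)\,dm_{u(y)}(x)\,dy .
\]
There are $k+1$ values of $\delta$, and at most $C/\delta$ values of $v$ for each of them. By Lemma~\ref{l:kru},
\[
\lambda_k(U)\le C(k+1)\,T_k^{s/(2N)}\to0 .
\]

We apply Proposition~\ref{p:blow} again, with these measures. Fix $\varphi\in C^1_c(B_{R_*})$ with $0\le\varphi\le1$ and $\varphi=1$ on $B_{R_*/2}$. Set
\[
M_k(w):=\int\varphi\,d(\hat m_k)_w,\qquad M(w):=\int\varphi\,d\hat m_w .
\]
The measure $(\hat m_k)_w$ is the push-forward of $m_{f(x_k)+d_kw}$, multiplied by $d_k/\cm(E_k)$. Consider the term of $\lambda_k$ with $\delta=d_k$ and with some $v$ such that $|v-f(x_k)|\le d_k$. By \eqref{f:shape}, its kernel satisfies $G(x-y)\ge c/|E_k|$ for $x,y\in R_*E_k$. Hence, for $k$ large,
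\[
\int_{B_{R_*}\cap\{|\hat u_k|\le5\}}M_k(\hat u_k(z))\,dz\le C\,\frac{\lambda_k(R_*E_k)}{\cm(E_k)}\to0 .
\]
By \eqref{f:profile} the functions $M_k$ are locally equi-Lipschitz, so they converge to $M$ locally uniformly. Fatou's lemma gives
\begin{equation}\label{f:omit}
M(\hat u(z))=0\qquad\text{for a.e. }z\in B_{R_*}\cap\{|\hat u|<5\}.
\end{equation}

The set $B_{R_*/2}\times\{M=0\}$ is $\hat m$-null, while the calm graph of $(\hat u,\hat m)$ has positive measure. So this graph contains a point $(z_0,w_0)$ with $M(w_0)>0$ and $|w_0|\le4$. By calmness, $\{|\hat u-w_0|\le\delta\}$ has positive Lebesgue measure for every $\delta>0$. Since $M$ is continuous, this contradicts \eqref{f:omit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}\,{\rm(ii)}]
Suppose that $|\df|(\Omega\setminus S)>0$. The reflection $x\mapsto-x$ changes the sign of $m$, so we may assume that $\df^+(\Omega\setminus S)>0$. By \eqref{f:acv}, \eqref{f:disint} and \eqref{f:W}, we have $W(\ut(x))\ne0$ for $|\df|$-a.e.\ $x$.

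By Lusin's theorem and countable decompositions, we can find a compact set $F$, a regular interval $\Lambda'$, a regular interval $\Lambda$ in its interior, and constants $\kappa,r_0,C_0>0$ with the following properties. The measure $\df\res F$ is nonnegative and nonzero; the function $f:=\ut|_F$ is continuous with values in $\Lambda$; and
\[
\mu(B_r(x))\le C_0r^{N-1+\kappa}\qquad\text{for }x\in F,\ r\le r_0 .
\]
Fix a dyadic $\delta_*<\min\{1,\dist(\Lambda,\partial\Lambda')\}$ satisfying \eqref{f:shape}. Shrink $F$ so that $\osc_Ff\le4\delta_*$, and let $U\Subset\Omega$ be an open neighborhood of $F$.

Summing the estimate of Remark~\ref{r:osc} over dyadic radii, we get
\[
\int_{B_r(x)}|u_{\Lambda'}-f(x)|\,dy\le Cr^{N+\theta_1}\qquad\text{for }x\in F,\ r\le r_0.
\]
For $\delta\le\delta_*$, the ellipsoid $E=E(x,f(x);T,\delta)$ lies in $B_{CT}(x)$. With $D:=N(N-1)/2$ and $T$ small, it follows that
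\[
\frac{|E\cap\{|u-f(x)|>\delta\}|}{|E|}\le CT^{\theta_1}\delta^{-D-1},\qquad
\frac{\mu(E)}{\cm(E)}\le CT^{\kappa}\delta^{-D-2}.
\]
Choose $\theta\in(0,1]$ with $\theta(D+2)<\min\{\theta_1,\kappa\}$. Then \eqref{f:calm} holds whenever $T$ is small and $T^\theta<\delta\le\delta_*$. By \eqref{f:disint}, the graph of $f$ is a calm graph, which contradicts Theorem~\ref{t:nocalm}.
\end{proof}

We now draw some consequences. Recall that $\Div\vq(u)\ll\hh$. The first corollary is therefore immediate from Theorem~\ref{t:main}. It applies in particular to all bounded entropy solutions.

\begin{corollary}\label{c:dim}
Assume \eqref{f:W}, and let $u$ be a quasi-solution with $\Div\A(u)=g\in L^1_{\rm loc}(\Omega)$. Then every entropy production $\Div\vq(u)-\eta'(u)g$ is concentrated on $S$ and vanishes on $\hh$-null sets. Thus it is singular with respect to the Lebesgue measure, and either it is zero or it has Hausdorff dimension exactly $N-1$.
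\end{corollary}

\begin{corollary}\label{c:sob}
Assume \eqref{f:W}, and let $u$ be a quasi-solution in $W^{\sigma,p}_{\rm loc}(\Omega)$, with $0<\sigma<1$, $p<\infty$ and $\sigma p>1$. Then
\[
\Div\vq(u)=\eta'(\ut)\Div\A(u)\qquad\text{in }\Omega
\]
for every entropy pair. In particular this holds if $u$ is H\"older continuous with any positive exponent.
\end{corollary}

\begin{proof}
It suffices to show that $\mu(S)=0$. For $\psi\in C_c(I)$, let $g_\psi(x):=\int\psi\,dm_x$. By \eqref{f:divq}, we have $g_\psi\mu=-\Div\vq(u)$ for a suitable entropy flux $\vq$. Letting $\psi$ vary in a countable dense set, we see that $\mu\ll\hh$.

Work in a ball $B\Subset\Omega$, and put $\gamma:=\sigma-1/p$. The function
\[
y\mapsto\int_B\frac{|u(y)-u(z)|^p}{|y-z|^{N+\sigma p}}\,dz
\]
is integrable on $B$. So its integral over $B_r(x)$ is $O(r^{N-1})$ for $\hh$-a.e.\ $x$. At such points the mean oscillation of $u$ on $B_r(x)$ is $O(r^\gamma)$.

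Furthermore, $\mu$-a.e.\ $x$ is a Lebesgue point with respect to $\mu$ of some $g_\psi$ with $g_\psi(x)\neq0$. Testing $g_\psi\mu=-\Div\vq(u)$ with a cutoff function between $B_r(x)$ and $B_{2r}(x)$, we find for small $r$
\[
\mu(B_r(x))\le C(x)\,r^{N-1+\gamma}+2^{-N-1}\mu(B_{2r}(x)).
\]
By iteration, $\mu(B_r(x))=O(r^{N-1+\gamma})$, so $x\notin S$.
\end{proof}

The threshold cannot be lowered, since a planar shock belongs to $W^{\sigma,p}_{\rm loc}$ whenever $\sigma p<1$.

\section{An example with nonzero defect}\label{s:opt}

We conclude by showing that, for $N\ge3$, the set $S$ in Theorem~\ref{t:main}(ii) cannot in general be replaced by a set of $\sigma$-finite $\hh$ measure. The construction is an iterated lamination, in the manner of convex integration.

\begin{example}\label{e:opt}
Let $N\ge3$ and $\va=\vb$. For every $\eps_0\in(0,1/24)$ we construct a quasi-solution $u\colon\R^N\to[0,1]$ such that $|\Div\A(u)|(\R^N)\le\eps_0$ and $\df\neq0$.

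\smallskip
\emph{Patches and their cost.}
Let $u$ take finitely many values in $[0,1]$, with Lipschitz interfaces. Consider an interface point with states $\alpha<\beta$ and unit normal $\nu$ pointing towards $\beta$. We define the \emph{cost} of $u$ as the integral over all interfaces of
\[
|(\A(\beta)-\A(\alpha))\cdot\nu|+\max_{v\in[\alpha,\beta]}(\A(\alpha)-\A(v))\cdot\nu .
\]
The cost bounds the mass of $\Div\A(u)$. For each $v$, it also bounds the mass of the negative part of $m_v=-\Div[(\A(u)-\A(v))\chi_{\{u>v\}}]$.

For a nonconstant polynomial $p$ of degree at most $3$, define $n(p)\in\R^N$ by $\vb\cdot n(p)=p'$. A \emph{patch of type $(\alpha,\beta,p)$} is an open ball in which $u=\alpha$ on one half and $u=\beta$ on the other, and in which $\nu$ times the area of the separating disc equals $n(p)$. The patch is \emph{admissible} if $p\ge0$ on $[\alpha,\beta]$ and $p(\alpha)=p(\beta)=0$. In this case it has no cost, and it contributes $\int_\alpha^\beta p$ to $m$. We call this number its mass.

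\smallskip
\emph{Two operations.}
Let $D$ be a patch of type $(\alpha,\beta,p)$ centered at $0$, and let $n=n(p)$. Let $\zeta\in C^\infty_c(D)$ satisfy $0\le\zeta\le1$ and $\zeta=1$ on $(1-\eps)D$, and let $r$ be small.
\begin{itemize}
\item[(a)] Suppose that $p=p_1+p_2$, with $n(p_1)$ and $n(p_2)$ linearly independent. Put $\xi:=n(p_1)-n(p_2)$, and replace the interface by the Lipschitz graph
\[
\{x:\ x\cdot n+r\zeta(x)\dist(x\cdot\xi/r,\Z)=0\}.
\]
In $(1-\eps)D$ the gradient of the defining function equals $2n(p_1)$ and $2n(p_2)$ on alternating strips.
\item[(b)] Given $\gamma\in(\alpha,\beta)$, set $u=\gamma$ on $\{|x\cdot n|<r\zeta(x)\}$.
\end{itemize}
We then cover most of the flat parts by finitely many small balls with disjoint closures in $D$. In case (a) we obtain patches of types $(\alpha,\beta,tp_1)$ and $(\alpha,\beta,tp_2)$. In case (b) we obtain patches of types $(\alpha,\gamma,tp)$ and $(\gamma,\beta,tp)$. For each of the two types, the sum of the factors $t>0$ is as close to $1$ as we wish. The remaining interfaces in $D$ have arbitrarily small area, and hence arbitrarily small cost. So, in any finite sequence of operations, we can treat each of these families as a single patch with $t=1$, at the price of arbitrarily small errors in mass and cost.

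\smallskip
\emph{Halving the jumps.}
For an admissible patch we have
\[
p=c_1(v-\alpha)^2(\beta-v)+c_2(v-\alpha)(\beta-v)^2,\qquad c_1,c_2\ge0 .
\]
Suppose that $c_1\ge c_2$; the other case is symmetric. If $c_2>0$, separate the two terms by (a). Given a large integer $k$, put
\[
h:=\frac{\beta-\alpha}{2k},\qquad v_j:=\alpha+jh,\qquad p_j:=c_1(v-v_j)^2(\beta-v).
\]
For $j=0,\dots,k-1$, apply (b) to $(v_j,\beta,p_j)$ with $\gamma=v_{j+1}$, and discard the lower patch. Then decompose the upper one by (a), according to
\[
p_j=p_{j+1}+2c_1h(v-v_{j+1})(\beta-v)+c_1h^2(\beta-v).
\]
The first two terms are admissible on $[v_{j+1},\beta]$, and we discard the third. Discarded patches are never modified again. Their cost is $O(h^2)$ at each step, and so is the loss of mass. The totals are therefore $O(h)$.

The final patch $(v_k,\beta,p_k)$ has half the original jump, and its mass is $1/16$ of that of $(v_0,\beta,p_0)$. Thus, up to arbitrarily small errors, at least $1/32$ of the original mass is carried by admissible patches with half the jump. The rest is carried by admissible patches whose jump has not increased. We repeat the procedure finitely many times on the latter. In this way we halve the jump with arbitrarily small cost and arbitrarily small loss of mass.

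\smallskip
\emph{The limit.}
Start from the planar shock between $0$ and $1$ with normal $n(v(1-v))$, and from a patch of type $(0,1,v(1-v))$, which has mass $1/6$. By iteration we obtain functions $u_j$ of cost at most $\eps_0$, and finite families of admissible patches with jumps at most $2^{-j}$ and total mass at least $1/12$. Their unions $O_j$ satisfy $\overline{O_{j+1}}\subset O_j$ and $|O_j|\to0$. Moreover $u_{j+1}=u_j$ outside $O_j$. Hence $u_j\to u$ in $L^1_{\rm loc}$, and $u$ has oscillation at most $2^{-j}$ on each ball of $O_j$. In particular, $u$ is essentially continuous at every point of the compact set $Z:=\bigcap_jO_j$.

The kinetic measures of $u_j$ are bounded as distributions, and their negative parts have mass at most $\eps_0$ at each level. So they are locally bounded, and $u$ is a quasi-solution with $|\Div\A(u)|(\R^N)\le\eps_0$. Passing to the limit separately in the positive and negative parts, on the compact sets $\overline{O_j}\times[0,1]$, we get
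\[
m(Z\times[0,1])\ge\tfrac1{12}-\eps_0 .
\]
For $\eta(v)=v^2/2$ the left-hand side equals $-\Div\vq(u)(Z)$. By Theorem~\ref{t:DOW} and the continuity of $u$ on $Z$, the measure $\Div\vq(u)$ vanishes on $Z\cap J$. Hence \eqref{f:chain} gives $\df(Z)\ge\frac1{12}-2\eps_0>0$.
\end{example}

\end{document}
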